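\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diag}{diag}

\title{The range of nonstable $K_1$ in real rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every increasing sequence of countable abelian groups is the sequence of component groups $\pi_0U(M_n(B))$ of a simple, separable, unital, quasidiagonal $C^*$-algebra $B$ of real rank zero. Thus Lin's injectivity theorem is the only constraint on this sequence, which Zhang had conjectured to be constant.
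\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a unital $C^*$-algebra and let $U_n(B)$ be the unitary group of $M_n(B)$. The nonstable $K_1$-groups of $B$ form a sequence
\begin{equation}\label{eq:sequence}
\pi_0U_1(B)\to\pi_0U_2(B)\to\pi_0U_3(B)\to\cdots
\end{equation}
with colimit $K_1(B)$. Suppose that $B$ has real rank zero, meaning that its invertible self-adjoint elements are dense among all self-adjoint elements. Then each $M_n(B)$ has real rank zero \cite[Theorem 2.10]{BP}, and a theorem of Lin \cite[Lemma 2.2]{Lin} says that each map $\pi_0U_n(B)\to K_1(B)$ is injective. For separable $B$, the sequence (\ref{eq:sequence}) is therefore an increasing sequence of countable abelian groups. Zhang conjectured that $\pi_0U_1(B)\to K_1(B)$ is also surjective, so that the sequence is constant (see \cite[Section 3]{AGOR}). We determine exactly which sequences occur.

\begin{theorem}\label{thm:main}
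Let $G_1\subseteq G_2\subseteq\cdots$ be countable abelian groups with union $G$. There are a simple, separable, unital, quasidiagonal $C^*$-algebra $B$ of real rank zero and an isomorphism $K_1(B)\cong G$ which identifies $\pi_0U_n(B)$ with $G_n$ for every $n\geq1$.
\end{theorem}

Every non-constant sequence gives a counterexample to Zhang's conjecture. For instance, $U_n(B)$ can be connected up to any prescribed value of $n$ and disconnected from there on. The sequence need not stabilise, and its maps need not split.

Rieffel \cite[Theorem 2.10]{Rieffel} showed that (\ref{eq:sequence}) is constant for algebras of stable rank one. Ara, Goodearl, O'Meara and Raphael \cite[Theorem 3.1]{AGOR} proved Zhang's conjecture for separative algebras, those in which $p\oplus p\sim p\oplus q\sim q\oplus q$ implies $p\sim q$. For general simple algebras, the map $\pi_0U_1(B)\to K_1(B)$ can fail to be surjective, by Villadsen \cite{Villadsen}, or injective, by Toms \cite{Toms}. Irregular simple algebras of real rank zero have appeared very recently: the preprint \cite{RR} constructs one with a nonzero finite projection $p$ such that $p\oplus p$ is properly infinite, and such an algebra is not separative (see also \cite{SR}). That example is nuclear. We make no such claim for ours, which are built by freely adjoining projections and partial isometries.

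The main work is to control what these adjunctions do to invertible elements. For a unital $C^*$-algebra $C$ and a projection $q\in M_r(C)$, let $F(C,q)\subseteq K_1(C)$ be the subgroup of classes $[u+1-q]$ with $u$ invertible in $qM_r(C)q$. If $q\precsim q'$, then $F(C,q)\subseteq F(C,q')$. Write $nq$ for the direct sum of $n$ copies of $q$, and put $F^\infty(C,q)=\bigcup_nF(C,nq)$.

\begin{proposition}\label{prop:extension}
Let $C$ be a separable, unital, residually finite-dimensional $C^*$-algebra. In each of the following two cases, $C$ is a unital subalgebra of an algebra $C'$ of the same kind, the inclusion identifies $K_1(C)$ with $K_1(C')$, and the listed properties hold.
\begin{enumerate}
\item[(1)] Let $h\in C$ be self-adjoint and let $\varepsilon>0$. Then $C'$ is generated by $C$ and a projection $p$ with
\[
p(h-\varepsilon)_+=(h-\varepsilon)_+,\qquad p(h+\varepsilon)_-=0\,.
\]
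Every finite-dimensional representation of $C$ extends to $C'$, and $F(C',q)=F(C,q)$ for every projection $q$ over $C$.
\item[(2)] Let $P,Q$ be projections over $C$, and let $\rho$ be a finite-dimensional representation with $\rk\rho(P)<\rk\rho(Q)$. Then $C'$ is generated by $C$ and the entries of a matrix $v$ with $v^*v=P$ and $vv^*\leq Q$. The representation $\rho$ extends to $C'$, and for every projection $q$ over $C$:
\begin{enumerate}
\item[(a)] $F(C',q)=F(C,q)$ if $\rk\rho(q)<\rk\rho(Q)$;
\item[(b)] $F(C',q)\subseteq F^\infty(C,q\oplus P\oplus Q)$.
\end{enumerate}
\end{enumerate}
\end{proposition}

Several ideas in the proof come from elsewhere. Adjoining an isomorphism of projective modules to a ring is due to Bergman \cite{Bergman}. We linearise polynomials as in Higman \cite{Higman}, and we obtain injectivity on $K_1$ from a homomorphism into matrices over $C$, in the spirit of Cuntz \cite{Cuntz}. Invertibility in all representations is converted into a quadratic inequality with scalar coefficients. This is the S-procedure of robust control \cite{MT}; see \cite{BGH} for the free setting. The point of the present argument is that a triangular factorisation of the scalar coefficient matrix turns the inequality into a homotopy which stays in the original corner. Apart from basic $K$-theory, the only results we quote are those of \cite{BP} and \cite{Lin} stated above, and the fact that the inclusion of a full corner in a separable $C^*$-algebra is a $K$-theory isomorphism \cite{Brown}.

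\emph{Notation:} From now on, representations are unital and act on a space $\mathbb{C}^d$. We abbreviate ``residually finite-dimensional'' to RFD. A projection over $C$ is a projection in some $M_r(C)$. When a representation is understood, we omit it from formulas.

\section{Proof of Theorem \ref{thm:main}}

In this section we assume Proposition \ref{prop:extension}. We start with an algebra in which $G_n$ is carried by a projection $y_n$, and which has a further projection $e$ carrying nothing. At stage $n$ we make $y_n$ subequivalent to $ne$. The algebra $B$ will be the corner of $e$ in the limit.

\begin{lemma}\label{lem:seed}
There are a separable unital RFD algebra $C_0$, mutually orthogonal projections $e,y_1,y_2,\ldots\in C_0$, and an identification $K_1(C_0)=G$ such that, with $z_n=e+y_1+\dots+y_n$:
\begin{enumerate}
\item[(1)] $F(C_0,y_n)=F^\infty(C_0,z_n)=G_n$ for all $n\geq1$;
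\item[(2)] the closed ideal generated by $e,y_1,y_2,\dots$ has codimension at most one;
\item[(3)] there is a character $\rho_0$ with $\rho_0(e)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose a presentation of $G$. The free abelian group on the pairs $(n,g)$, where $g\in G_n$, maps onto $G$. Enumerate the nonzero elements of the kernel as $w_1,w_2,\dots$. Let $I$ be the set of triples $(n,g,t)$ with $t\geq1$ an integer. Let $R$ consist of the relations $(n,g,t)-(n,g,t+1)$ and, for each $t$, the relation $w_t$ written in the generators with last coordinate $t$. This presents $G$, and each generator occurs in at most three relations. Write $r=\sum_im_{ri}\,i$ for $r\in R$. The \emph{level} of $(n,g,t)$ is $n$, and the level of a relation is the largest level of a generator occurring in it.

Let $V=I\sqcup R\sqcup R'\sqcup\{\ast\}$, where $R'=\{r':r\in R\}$ is a copy of $R$ with the same levels, and $\ast$ has no level. Let $D\subseteq\ell^\infty(V)$ be generated by $1$, the point masses $\delta_v$, and the indicator functions $\chi_n$ of the sets of points of level $n$. It is an AF algebra, and these projections generate $K_0(D)$.

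For $i\in I$ put $k_i=1+\sum_r|m_{ri}|$. Define unital homomorphisms $\alpha_i,\beta_i$ from $D$ to the diagonal of $M_{k_i}(\mathbb{C})$ as follows. In the first entry both evaluate at $i$. Each $r\in R$ accounts for $|m_{ri}|$ further entries. In these, $\beta_i$ evaluates at $r$ and $\alpha_i$ at $r'$ if $m_{ri}>0$, and the roles are reversed if $m_{ri}<0$. We have $\alpha_i(\chi_n)=\beta_i(\chi_n)$, and for fixed $v$ both maps vanish on $\delta_v$ for all but finitely many $i$. Hence $\|\alpha_i(d)-\beta_i(d)\|\to0$ as $i\to\infty$, for every $d\in D$.

Let $C_0$ be the algebra of pairs $((f_i)_{i\in I},d)$ with $d\in D$, $f_i\in C([0,1],M_{k_i}(\mathbb{C}))$ and
\[
f_i(0)=\alpha_i(d),\qquad f_i(1)=\beta_i(d),\qquad \|f_i-\alpha_i(d)\|\to0\,.
\]
It is separable, unital and RFD, and it is an extension
\[
0\to\bigoplus_{i\in I}C_0\bigl((0,1),M_{k_i}(\mathbb{C})\bigr)\to C_0\to D\to0\,.
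\]
The $K_1$-group of the ideal is free abelian on $I$. Lifting a projection $d\in D$ by linear interpolation shows that the exponential map sends $[d]$ to $\sum_i(\rk\beta_i(d)-\rk\alpha_i(d))\,i$. So it sends $[\delta_r]$ to $r$, $[\delta_{r'}]$ to $-r$, and the other generators to zero. Since $K_1(D)=0$, we get $K_1(C_0)=G$.

Put $e=(0,\delta_\ast)$ and $y_n=((\alpha_i(\chi_n))_i,\chi_n)$, with constant functions in the first coordinate. If $i$ has level $n$, the first entry of $\alpha_i(\chi_n)$ is $1$, and a loop in this entry represents the generator $i$. Thus $G_n\subseteq F(C_0,y_n)$. If $i$ has level greater than $n$, then so does every relation in which it occurs, and the $i$th component of $z_n$ vanishes. Cutting the extension down by $z_n$ therefore shows that $K_1(z_nC_0z_n)$ is generated by the classes $i$ of level at most $n$. So $F^\infty(C_0,z_n)\subseteq G_n$, and (1) follows.

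The ideal in (2) contains the kernel of $C_0\to D$, and its image in $D$ contains every $\delta_v$ and $\chi_n$. This proves (2). For (3), evaluate $d$ at $\ast$.
\end{proof}

By a \emph{stage $n$} we mean a separable RFD algebra $C_n$, containing $C_0$ as a unital subalgebra, together with a representation $\rho_n$, such that:
\begin{enumerate}
\item[(i)] $G=K_1(C_0)\to K_1(C_n)$ is an isomorphism;
\item[(ii)] $F(C_n,ke)=G_k$ for $1\leq k\leq n$;
\item[(iii)] $F^\infty(C_n,z_m)\subseteq G_m$ for all $m>n$;
\item[(iv)] $\rk\rho_n(y_m)<\rk\rho_n(e)$ for all $m\geq1$;
\item[(v)] $C_n$ is the sum of $C_0$ and the closed ideal generated by $e$.
\end{enumerate}
By Lemma \ref{lem:seed}, the pair $(C_0,\rho_0)$ is a stage $0$.

\begin{lemma}\label{lem:step}
Let $(C_{n-1},\rho_{n-1})$ be a stage $n-1$. Let $h\in eC_{n-1}e$ be self-adjoint, let $r\in eC_{n-1}e$ be a nonzero projection, and let $0<\varepsilon<1$. There is a stage $(C_n,\rho_n)$ with $C_{n-1}\subseteq C_n$ such that:
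\begin{enumerate}
\item[(1)] $y_n\precsim ne$ over $C_n$;
\item[(2)] $h$ is within $2\varepsilon$ of an invertible self-adjoint element of $eC_ne$;
\item[(3)] $e\precsim Nr$ over $C_n$ for some $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We make three extensions $C_{n-1}\subseteq C'\subseteq C''\subseteq C_n$.

First apply Proposition \ref{prop:extension}(2) with $P=y_n$, $Q=ne$ and $\rho=\rho_{n-1}$, which is allowed by (iv). Part (a) gives $F(C',ke)=G_k$ for $k<n$. For $m\geq n$, both $P$ and $Q$ are subequivalent to multiples of $z_m$. Part (b) therefore gives
\begin{equation}\label{eq:upper}
F^\infty(C',z_m)\subseteq F^\infty(C_{n-1},z_m)\subseteq G_m\qquad(m\geq n)\,.
\end{equation}
It follows that
\[
G_n\subseteq F(C',y_n)\subseteq F(C',ne)\subseteq F^\infty(C',z_n)\subseteq G_n\,.
\]
The entries of the new partial isometry lie in the ideal generated by $e$. So $C'$, with an extension of $\rho_{n-1}$, is a stage $n$ satisfying (1).

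Next apply Proposition \ref{prop:extension}(1) to $h'=h-(1-e)$ and $\varepsilon$. The new projection $p$ satisfies $p\leq e$, because $(h'+\varepsilon)_-\geq(1-\varepsilon)(1-e)$. So $C''$, with an extension $\rho''$ of the representation, is again a stage $n$. Put $k=(h'-\varepsilon)_+-(h'+\varepsilon)_-$ and $s=2p-1$. Then $k+\varepsilon s=s(|k|+\varepsilon)$ is self-adjoint and invertible, commutes with $e$, and lies within $2\varepsilon$ of $h'$. Compressing by $e$ gives (2).

Finally, choose a representation $\sigma$ of $C''$ with $\sigma(r)\neq0$. Let $\rho$ be the sum of $\sigma$ and $1+\dim\sigma$ copies of $\rho''$; it satisfies (iv). Choose $N>n\rk\rho(e)$ and apply Proposition \ref{prop:extension}(2) with $P=e$ and $Q=Nr$. Part (a) preserves (ii), part (b) preserves (iii) as in (\ref{eq:upper}), and (i), (iv) and (v) are preserved as before. The result is a stage $n$ satisfying (1)--(3).
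\end{proof}

Apply Lemma \ref{lem:step} repeatedly. Once $C_j$ is constructed, choose a countable dense set of self-adjoint elements of $eC_je$ and a countable dense set of its nonzero projections. By a diagonal enumeration, we arrange that each chosen projection is used as $r$ at some later stage, and that each chosen self-adjoint element is used as $h$ with arbitrarily small $\varepsilon$. Put
\[
C_\infty=\overline{\bigcup_nC_n},\qquad B=eC_\infty e\,.
\]

The algebra $B$ is separable and unital. It is quasidiagonal, being the closure of an increasing union of RFD algebras, and it has real rank zero by Lemma \ref{lem:step}(2). Hence every nonzero closed ideal of $B$ contains a nonzero projection. That projection is close to, and so equivalent to, one of the chosen projections $r$. By Lemma \ref{lem:step}(3) the ideal contains $e$. Thus $B$ is simple.

Let $J$ be the closed ideal of $C_\infty$ generated by $e$. It contains every $y_n$, so by (v) and Lemma \ref{lem:seed}(2) the algebra $C_\infty$ is either $J$ or $J$ with a unit adjoined. As $B$ is a full corner of $J$, the inclusions induce isomorphisms
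\[
K_1(B)\cong K_1(J)\cong K_1(C_\infty)=G\,.
\]
Every invertible element of $M_n(B)$ is homotopic to an invertible element of some $M_n(eC_je)$. By (ii), the image of $\pi_0U_n(B)$ in $G$ is therefore $\bigcup_jF(C_j,ne)=G_n$. By Lin's theorem, $\pi_0U_n(B)$ maps isomorphically onto this image. This proves Theorem \ref{thm:main}.

\begin{remark}
Let $0<k<n$. The unitary orbit of $\diag(1_k,0_{n-k})\in M_n(B)$ is the base of a fibre bundle with total space $U_n(B)$ and fibre $U_k(B)\times U_{n-k}(B)$. Its set of components is therefore $G_n/G_{\max(k,n-k)}$. In particular, unitarily equivalent projections in a simple algebra of real rank zero need not be homotopic, so separativity cannot be omitted from \cite[Theorem 3.3]{AGOR}.
\end{remark}

\section{Proof of Proposition \ref{prop:extension}}

Both parts use the next two lemmas. The first is the form of the S-procedure that we need.

\begin{lemma}\label{lem:separation}
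Let $\mathcal{W}$ be a set with operations $w\oplus w'$ and $tw$ for $t\geq0$, and let $\mathcal{E}$ be a finite-dimensional real normed space. Suppose that $\|w\|^2\geq0$, $\Delta(w)\geq0$ and $\Gamma(w)\in\mathcal{E}$ are additive and homogeneous of degree two in $w$, and that $\|\Gamma(w)\|$ is at most a constant times $\|w\|^2$. Assume that there is no sequence in $\mathcal{W}$ along which
\[
\|w\|=1,\qquad\Gamma(w)\to0,\qquad\Delta(w)\to0\,.
\]
Then there are $\kappa>0$ and a non-empty open set of functionals $\lambda\in\mathcal{E}^*$ such that
\[
\lambda(\Gamma(w))+\kappa\Delta(w)\geq\|w\|^2\qquad\text{for all }w\in\mathcal{W}\,.
\]
\end{lemma}

\begin{proof}
The set of pairs $(\Gamma(w),\Delta(w))$ with $\|w\|=1$ is convex, as one sees by forming $\sqrt{t}\,w\oplus\sqrt{1-t}\,w'$. Its closure does not contain $0$. So there are $\lambda$ and $\kappa$ with $\lambda(\Gamma)+\kappa\Delta\geq2$ on this set. We may increase $\kappa$, since $\Delta\geq0$. A small change of $\lambda$ keeps the expression at least $1$, since $\Gamma$ is bounded on the set. The claim follows by homogeneity.
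\end{proof}

\begin{lemma}\label{lem:continuity}
Let $(u_t)_{t\in[0,1]}$ be a continuous path in a unital $C^*$-algebra such that each $u_t^*u_t$ is invertible. If $u_1$ is invertible, then so is each $u_t$.
\end{lemma}

\begin{proof}
The elements $u_t(u_t^*u_t)^{-1}u_t^*$ form a continuous path of projections ending at $1$, and such a path is constant.
\end{proof}

We turn to part (1). For a representation $\pi$ of $C$ on $H$, let $E^+$ and $E^-$ be the spectral projections of $\pi(h)$ for $[\varepsilon,\infty)$ and $(-\infty,-\varepsilon]$. Call a projection $p$ on $H$ \emph{admissible} if $E^+\leq p\leq1-E^-$. Form the product of the algebras $B(H)$ over all pairs $(\pi,p)$ with $p$ admissible, and let $C'$ be the $C^*$-subalgebra generated by $C$ and the tautological projection, again written $p$.

The algebra $C'$ is separable and RFD, and $p$ satisfies the required relations. Every $\pi$ has an admissible projection, namely $E^+$. So every $\pi$ extends to $C'$, and $C\to C'$ is injective. Fix a continuous function $\mathbb{R}\to[0,1]$ which is $0$ on $(-\infty,-\varepsilon]$ and $1$ on $[\varepsilon,\infty)$, and let $f\in C$ be its value at $h$.

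\begin{lemma}\label{lem:injective}
The map $K_1(C)\to K_1(C')$ is injective.
\end{lemma}

\begin{proof}
If no $\pi(h)$ has an eigenvalue in $(-\varepsilon,\varepsilon)$, then $p=f$ and $C'=C$. Otherwise, choose a representation $\sigma$ on $\mathbb{C}^d$ such that $\sigma(h)=\diag(\lambda_1,\dots,\lambda_d)$ with $|\lambda_1|<\varepsilon$. Define
\[
\psi\colon C\to M_{1+d}(C),\qquad\psi(a)=\diag(a,\sigma(a))\,,
\]
regarding $\sigma(a)$ as a scalar matrix over $C$. Consider the projection
\[
\tilde p=\begin{pmatrix}f&\sqrt{f-f^2}\\ \sqrt{f-f^2}&1-f\end{pmatrix}\oplus\diag(\theta_2,\dots,\theta_d)\,,
\]
where $\theta_j=1$ if $\lambda_j\geq\varepsilon$ and $\theta_j=0$ otherwise. For every $\pi$, the projection $\pi(\tilde p)$ is admissible for $\pi\circ\psi$. Since $C$ is RFD, it follows that $\psi$ extends to $C'$ with $p\mapsto\tilde p$. Finally, $\psi$ induces the identity of $K_1(C)$, because $K_1(M_d(\mathbb{C}))=0$.
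\end{proof}

The next lemma gives $F(C',q)=F(C,q)$. Taking $q=1_r$, it also gives surjectivity on $K_1$, so it completes part (1).

\begin{lemma}\label{lem:projection}
Let $q\in M_r(C)$ be a projection. Every invertible element $u$ of $qM_r(C')q$ is homotopic, through invertible elements, to an invertible element of $qM_r(C)q$.
\end{lemma}

\begin{proof}
After a small perturbation, each entry of $u$ is a sum of words $a_0pa_1p\cdots pa_k$ with $a_i\in C$. Number all occurrences of $p$ as $1,\dots,m$, reading each word from right to left. When $u$ is applied to a vector $x$, let $\xi_j$ be the vector obtained just after the $j$th occurrence. We get matrices $a=qaq$, $b=qb$, $c=cq$ and $N$ over $C$, with $N$ strictly lower triangular, such that $y=ux$ is computed by
\begin{equation}\label{eq:recursion}
\xi=p(cx+N\xi),\qquad y=ax+b\xi\,.
\end{equation}
Here $p$ acts diagonally on $\xi=(\xi_1,\dots,\xi_m)$.

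A \emph{configuration} $w$ consists of a representation of $C$ on a space $H$ and vectors $x\in qH^r$ and $\xi,\eta\in H^m$ with
\[
E^-\xi_j=0,\qquad E^+\eta_j=0,\qquad\xi+\eta=cx+N\xi\,.
\]
Configurations can be scaled and added by direct sum. Put $y=ax+b\xi$ and
\[
\|w\|^2=\|x\|^2+\|\xi\|^2+\|\eta\|^2,\quad\Gamma(w)=(\langle\xi_i,\eta_j\rangle)_{i,j},\quad\Delta(w)=\|y\|^2\,.
\]

We check the hypothesis of Lemma \ref{lem:separation}. Suppose that $\|w\|=1$, and that $\|y\|$ and all $|\langle\xi_i,\eta_j\rangle|$ are at most $\delta$, where $0<\delta<1$. Put $\xi_j^0=(1-E^+)\xi_j$ and $T=\sum_j\xi_j^0(\xi_j^0)^*$. The positive operator $T$ is supported on $1-E^+-E^-$, so
\[
p=E^++\chi_{(\delta,\infty)}(T)
\]
is admissible. Since $\langle\xi_i^0,\eta_j\rangle=\langle\xi_i,\eta_j\rangle$, we have
\begin{gather*}
\|(1-p)\xi_j\|^2\leq\|(1-p)T(1-p)\|\leq\delta\,,\\
\|p\eta_j\|^2\leq\delta^{-1}\langle T\eta_j,\eta_j\rangle\leq m\delta\,.
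\end{gather*}
Thus the first equation of (\ref{eq:recursion}) holds up to $O(\sqrt\delta)$. As $pN$ is nilpotent, $(1-pN)^{-1}$ is bounded independently of the representation. Hence $\xi=(1-pN)^{-1}pcx+O(\sqrt\delta)$ and $ux=y+O(\sqrt\delta)$. Since $u$ is invertible over $C'$, the vectors $x$, $\xi$ and $\eta$ are all $O(\sqrt\delta)$, with constants independent of $w$. For small $\delta$ this contradicts $\|w\|=1$.

We obtain $\kappa>0$ and a non-empty open set of matrices $D\in M_m(\mathbb{C})$ such that
\begin{equation}\label{eq:certificate}
\kappa\|y\|^2\geq\|x\|^2+\operatorname{Re}\langle D\xi,\eta\rangle
\end{equation}
for all configurations. By Gaussian elimination, a dense set of matrices have the form $UL$, where $U$ is upper unitriangular and $L$ is lower triangular with non-real diagonal entries. Choose $D$ of this form and put $A=L^{-1}U^*$. Then $A$ is lower triangular with non-real diagonal entries, and $DA=UU^*$ is positive.

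For $t\in[0,1]$ put $f_t=(1-t)f+tp\in C'$ and
\[
Z_t=(1-N)Af_t+1-f_t\in M_m(C')\,.
\]
This matrix is lower triangular. Its diagonal entries $A_{jj}f_t+1-f_t$ are invertible, because $0\leq f_t\leq1$ and the segment from $1$ to $A_{jj}$ avoids $0$. So we can define a continuous path
\[
u_t=a+bAf_tZ_t^{-1}c\in qM_r(C')q\,.
\]

Fix an admissible pair $(\pi,p)$ and $x\in qH^r$. Put
\[
\zeta=Z_t^{-1}cx,\qquad\xi=Af_t\zeta,\qquad\eta=(1-f_t)\zeta\,.
\]
Since $A$ is scalar, $E^-f_t=0$ and $E^+f_t=E^+$, this is a configuration, and $y=u_tx$. Moreover,
\[
\langle D\xi,\eta\rangle=\langle(DA\otimes f_t(1-f_t))\zeta,\zeta\rangle\geq0\,.
\]
By (\ref{eq:certificate}) we get $u_t^*u_t\geq\kappa^{-1}q$. For $t=1$ we have $\xi=p(\xi+\eta)$, so (\ref{eq:recursion}) holds and $u_1=u$. By Lemma \ref{lem:continuity}, every $u_t$ is invertible. The element $u_0$ lies in the unital $C^*$-subalgebra $qM_r(C)q$, so it is invertible there.
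\end{proof}

We now prove part (2). We may assume that $P,Q\in M_l(C)$. Consider all pairs $(\pi,v)$, where $\pi$ is a representation of $C$ on $H$ and $v\in M_l(B(H))$ satisfies $v^*v=\pi(P)$ and $vv^*\leq\pi(Q)$. In the product of the algebras $B(H)$ over these pairs, let $C'$ be generated by $C$ and the entries of the tautological matrix $v$. This algebra is separable and RFD. A representation $\pi$ occurs in a pair exactly when $\rk\pi(P)\leq\rk\pi(Q)$. This holds for $\rho$, and it holds for any representation after adding enough copies of $\rho$. So $\rho$ extends to $C'$, and $C\to C'$ is injective.

For injectivity on $K_1$, let $\psi(a)=\diag(a,\rho(a),\dots,\rho(a))$, with $l$ copies of the scalar matrix $\rho(a)$. Over $C$ we have
\[
\psi(P)\precsim(l+l\rk\rho(P))1_C\precsim(l\rk\rho(Q))1_C\precsim\psi(Q)\,.
\]
Sending $v$ to a partial isometry which implements this subequivalence extends $\psi$ to $C'$. We conclude as in Lemma \ref{lem:injective}. Surjectivity on $K_1$ follows from (b), so it remains to prove (a) and (b).

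Let $u\in qM_r(C')q$ be invertible. We may assume that it is a polynomial in $v$ and $v^*$ whose coefficients are matrices over $C$. It is convenient to complete $v$ to a unitary. A \emph{frame} is a representation $\pi$ of $C$ together with a Hilbert space $K$ of dimension $\rk\pi(Q)-\rk\pi(P)\geq0$. For a frame, put
\[
S=\ran\pi(P)\oplus K,\qquad T=\ran\pi(Q)\,.
\]
Every unitary $W\colon S\to T$ gives a pair $(\pi,v)$ by restriction to $\ran\pi(P)$.

Consider operators between finite direct sums of $\ran q$, $\ran P$, $\ran Q$ and $K$. Call such an operator \emph{standard} if it is the direct sum of a fixed matrix over $C$, acting between the summands of the first three kinds, and a fixed scalar matrix, acting between the copies of $K$. Standard operators make sense in every frame, and are closed under sums and products. We can also regard them as matrices over $C'$, by letting $K$ stand for the projection $g=Q-vv^*$. In that case $W$ stands for the row $(v\ \ g)$.

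Number the occurrences of $v$ and $v^*$ in $u$ as before. For an occurrence $j$ of $v$, put $(I_j,O_j,W_j)=(S,T,W)$. For an occurrence of $v^*$, put $(I_j,O_j,W_j)=(T,S,W^*)$. There are standard operators $a,b,c,N$, with $N$ strictly lower triangular, such that $y=ux$ is computed by
\begin{equation}\label{eq:system}
\zeta=cx+N\omega,\qquad y=ax+b\omega
\end{equation}
together with
\begin{equation}\label{eq:feedback}
\omega_j=W_j\zeta_j\qquad(1\leq j\leq m)\,.
\end{equation}
Here $\zeta_j\in I_j$ is the input and $\omega_j\in O_j$ the output of the $j$th occurrence.

\begin{lemma}\label{lem:diagonal}
The operators $a,b,c,N$ can be chosen so that, for some nonzero real numbers $\mu_j$ and some $\kappa,\delta>0$,
\begin{equation}\label{eq:diagonal}
\sum_j\mu_j\bigl(\|\omega_j\|^2-\|\zeta_j\|^2\bigr)+\kappa\|y\|^2\geq\delta\bigl(\|x\|^2+\|\omega\|^2\bigr)
\end{equation}
in every frame and for all $x$ and $\omega$, where $\zeta$ and $y$ are given by (\ref{eq:system}).
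\end{lemma}

\begin{proof}
A configuration $w$ is now a frame with vectors $x$ and $\omega$, not required to satisfy (\ref{eq:feedback}). Of the two vectors $\zeta_j$ and $\omega_j$, let $s_j$ be the one in $S$ and $t_j$ the one in $T$. Put $\|w\|^2=\|x\|^2+\|\omega\|^2$ and $\Delta(w)=\|y\|^2$, and let $\Gamma(w)$ be the Hermitian matrix
\[
\bigl(\langle s_i,s_j\rangle-\langle t_i,t_j\rangle\bigr)_{i,j}\,.
\]

Suppose that $\|w\|=1$, $\Gamma(w)\to0$ and $y\to0$ along a sequence. Adding copies of the frame of $\rho$ with zero vectors, we may assume $\dim S\geq m$. View $s$ and $t$ as maps from $\mathbb{C}^m$ to $S$ and $T$, and write $s=V_s|s|$ and $t=V_t|t|$ with isometries $V_s,V_t$. Since $s^*s-t^*t\to0$, we have $|s|-|t|\to0$. Choose a unitary $W\colon S\to T$ with $WV_s=V_t$. Then $Ws_j-t_j\to0$, so (\ref{eq:feedback}) holds up to an error tending to zero. As in Lemma \ref{lem:projection}, it follows that $ux\to0$, then $x\to0$, and then $\omega\to0$. This is a contradiction.

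Lemma \ref{lem:separation} gives a non-empty open set of Hermitian matrices $D$ with
\[
\langle Ds,s\rangle-\langle Dt,t\rangle+\kappa\|y\|^2\geq\|w\|^2\,,
\]
where now $s\in S^m$ and $t\in T^m$. We may take $D=L^*\Lambda L$, with $L$ lower unitriangular and $\Lambda$ real, diagonal and invertible, since such matrices are dense. Put $s'=Ls$ and $t'=Lt$. Name the entries $s_j'$ and $t_j'$ as $\zeta_j'$ and $\omega_j'$ by the same rule as before.

Both $\zeta_j'$ and $\omega_j'-\omega_j$ are obtained from $x,\omega_1,\dots,\omega_{j-1}$ by standard operators. Hence $(x,\omega)\mapsto(x,\omega')$ is standard and unitriangular, and has a standard inverse. In the new variables, $\zeta'$ and $y$ are given by a system of the form (\ref{eq:system}), again with $N$ strictly lower triangular. Condition (\ref{eq:feedback}) says that $t_j=Ws_j$ for all $j$. As $L$ is scalar, this is equivalent to $t_j'=Ws_j'$ for all $j$. So the new system still computes $u$. It satisfies (\ref{eq:diagonal}) with $\mu_j=\pm\Lambda_{jj}$.
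\end{proof}

Fix such a system, and write $\mathbf{W}=\bigoplus_jW_j$. Then
\[
u=a+b(1-\mathbf{W}N)^{-1}\mathbf{W}c,\qquad a\in qM_r(C)q\,.
\]
Assertion (a) follows from a dimension count in the single representation $\rho$.

\begin{lemma}
If $\rk\rho(q)<\rk\rho(Q)$, then $u$ is homotopic to $a$ through invertible elements of $qM_r(C')q$.
\end{lemma}

\begin{proof}
We claim that all $\mu_j$ are positive. If not, let $j$ be the largest index with $\mu_j<0$. In the frame of $\rho$, the space $O_j$ has dimension $\rk\rho(Q)$, whereas $b$ takes values in a space of dimension $\rk\rho(q)$. So there is a nonzero $\omega$, supported in the $j$th entry, with $b\omega=0$. Take $x=0$. Then $y=0$, and $\zeta_i=0$ for $i\leq j$. The left side of (\ref{eq:diagonal}) equals
\[
\mu_j\|\omega_j\|^2-\sum_{i>j}\mu_i\|\zeta_i\|^2<0\,,
\]
which is impossible. This proves the claim.

For $t\in[0,1]$ put $u_t=a+tb(1-t\mathbf{W}N)^{-1}\mathbf{W}c$. Then $y=u_tx$ is computed by (\ref{eq:system}) together with $\omega_j=tW_j\zeta_j$. For these vectors the sum in (\ref{eq:diagonal}) is at most zero, so $u_t^*u_t\geq\delta\kappa^{-1}q$. Now apply Lemma \ref{lem:continuity}.
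\end{proof}

The last lemma is assertion (b), and it completes the proof of Proposition \ref{prop:extension}.

\begin{lemma}
The class of $u$ lies in the image of $F^\infty(C,q\oplus P\oplus Q)$.
\end{lemma}

\begin{proof}
Call $j$ positive or negative according to the sign of $\mu_j$. For $t\in[0,1]$ define an endomorphism $M_t$ of $\ran q\oplus\bigoplus_jO_j$ over $C'$ by
\[
M_t(x,\omega)=\bigl(y,\ (\omega_j-tW_j\zeta_j)_{j\text{ positive}},\ (t\omega_j-W_j\zeta_j)_{j\text{ negative}}\bigr)\,.
\]
At $t=1$ this is
\[
M_1=\begin{pmatrix}a&b\\-\mathbf{W}c&1-\mathbf{W}N\end{pmatrix}.
\]
The lower right block is unitriangular and its Schur complement is $u$. So $M_1$ is invertible and has the same $K_1$-class as $u$.

Suppose that $(x,\omega)$ is a unit vector with $\|M_t(x,\omega)\|\leq\theta\leq1$. Then $\|y\|\leq\theta$. Also $\|\omega_j\|\leq\|\zeta_j\|+\theta$ for positive $j$, and $\|\zeta_j\|\leq\|\omega_j\|+\theta$ for negative $j$. The left side of (\ref{eq:diagonal}) is therefore at most a constant times $\theta$. Thus $M_t$ is bounded below, uniformly in $t$ and in the pair $(\pi,v)$. By Lemma \ref{lem:continuity}, $M_0$ is invertible and $[M_0]=[u]$.

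Write $M_0=XY$, where
\[
Y(x,\omega)=\bigl(y,\ (\omega_j)_{j\text{ positive}},\ (\zeta_j)_{j\text{ negative}}\bigr)\,,
\]
and where $X$ acts by $-W_j$ in the negative entries and by the identity elsewhere. The operator $Y$ is standard and invertible. Since $K\neq0$ in the frame of $\rho$, the scalar part of $Y$ is an invertible, hence square, matrix. Counting copies of $K$ in its source and target shows that the negative indices comprise equally many occurrences of $v$ and of $v^*$. Pair them off. Let $\Pi$ be the permutation of summands which identifies $I_j$ with $O_{j'}$ and $I_{j'}$ with $O_j$ for each pair $\{j,j'\}$, and which fixes the other summands. Then
\[
M_0=(X\Pi^{-1})(\Pi Y)\,.
\]

The first factor is a direct sum of an identity and blocks $-\left(\begin{smallmatrix}0&W\\W^*&0\end{smallmatrix}\right)$. It is a self-adjoint unitary, so its class vanishes. The second factor is a standard automorphism. Its scalar part is homotopic to the identity. Its remaining part is an invertible element over $C$, in the corner of a direct sum of copies of $q$, $P$ and $Q$. This element represents $[u]$.
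\end{proof}

\begin{thebibliography}{99}

\bibitem{AGOR}
P.~Ara, K.~R. Goodearl, K.~C. O'Meara and R.~Raphael, \emph{$K_1$ of separative exchange rings and $C^*$-algebras with real rank zero}, Pacific J. Math. \textbf{195} (2000), 261--275.

\bibitem{BGH}
J.~A. Ball, G.~J. Groenewald and S.~ter Horst, \emph{Bounded Real Lemma and structured singular value versus diagonal scaling: the free noncommutative setting}, arXiv:1408.0519.

\bibitem{Bergman}
G.~M. Bergman, \emph{Coproducts and some universal ring constructions}, Trans. Amer. Math. Soc. \textbf{200} (1974), 33--88.

\bibitem{Brown}
L.~G. Brown, \emph{Stable isomorphism of hereditary subalgebras of $C^*$-algebras}, Pacific J. Math. \textbf{71} (1977), 335--348.

\bibitem{BP}
L.~G. Brown and G.~K. Pedersen, \emph{$C^*$-algebras of real rank zero}, J. Funct. Anal. \textbf{99} (1991), 131--149.

\bibitem{Cuntz}
J.~Cuntz, \emph{The $K$-groups for free products of $C^*$-algebras}, Proc. Sympos. Pure Math. \textbf{38}, Part 1, Amer. Math. Soc., 1982, 81--84.

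\bibitem{Higman}
G.~Higman, \emph{The units of group-rings}, Proc. London Math. Soc. (2) \textbf{46} (1940), 231--248.

\bibitem{Lin}
H.~Lin, \emph{Approximation by normal elements with finite spectra in $C^*$-algebras of real rank zero}, Pacific J. Math. \textbf{173} (1996), 443--489.

\bibitem{MT}
A.~Megretski and S.~Treil, \emph{Power distribution inequalities in optimization and robustness of uncertain systems}, J. Math. Systems Estim. Control \textbf{3} (1993), 301--319.

\bibitem{Rieffel}
M.~A. Rieffel, \emph{The homotopy groups of the unitary groups of non-commutative tori}, J. Operator Theory \textbf{17} (1987), 237--254.

\bibitem{Toms}
A.~S. Toms, \emph{A simple $C^*$-algebra which is not $K_1$-injective}, arXiv:2609.09535.

\bibitem{Villadsen}
J.~Villadsen, \emph{Comparison of projections and unitary elements in simple $C^*$-algebras}, J. Reine Angew. Math. \textbf{549} (2002), 23--45.

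\bibitem{RR}
\emph{On simple $C^*$-algebras of real rank zero}, preprint, arXiv:2612.22470.

\bibitem{SR}
\emph{On the stable rank of simple $C^*$-algebras of real rank zero}, preprint, arXiv:2612.24204.

\end{thebibliography}

\end{document}
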